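\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\B}{\mathfrak B}
\newcommand{\X}{\mathscr X}
\newcommand{\A}{\mathscr A}
\newcommand{\C}{\mathscr C}
\newcommand{\D}{\mathscr D}
\newcommand{\Lat}{\mathscr L}
\newcommand{\oz}{\mathbin{\text{\textcircled{\scriptsize z}}}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

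\title{A Hadamard space admits expanders or contains buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a sequence of $3$-regular graphs for which every Hadamard space
$X$ satisfies the following alternative: the graphs are expanders with respect
to $X$, or $X$ contains almost isometric copies of all finite subsets of the
Euclidean cone over the Tits building of $\GL_d(\F)$, for every $d$ and every
finite field $\F$. Consequently, these graphs are expanders with respect to
every Hadamard space of nontrivial Markov type, and with respect to every
Hadamard space whose $n$-point subsets embed into Hilbert space with distortion
$o(\log n)$. This solves the existence problem for expanders in all Hadamard
spaces except those that are extremal for Bourgain's embedding theorem; in
general the problem remains open. The proof identifies the case of equality in
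a nonlinear Efron--Stein inequality.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

Let $G$ be a finite regular graph, possibly with loops and multiple edges, with
vertex set $V_G$ and normalized adjacency matrix $A_G$. For a metric space
$(X,d_X)$, denote by $\gamma(G,d_X^2)$ the infimum of all $\gamma>0$ such that
every $f:V_G\to X$ satisfies
\begin{equation}\label{eq:gamma}
\frac{1}{|V_G|^2}\sum_{u,v\in V_G}d_X(f(u),f(v))^2\le
\frac{\gamma}{|V_G|}\sum_{u,v\in V_G}(A_G)_{uv}\,d_X(f(u),f(v))^2 .
\end{equation}
Regular graphs $\{G_n\}_{n=1}^\infty$ of a fixed degree form an
\emph{expander sequence with respect to $X$} if $|V_{G_n}|\to\infty$ and
$\sup_n\gamma(G_n,d_X^2)<\infty$. If such graphs exist we say that $X$
\emph{admits expanders}. When $X$ is a Hilbert space,
$\gamma(G,d_X^2)=1/(1-\lambda_2(G))$, where $\lambda_2(G)$ is the second
eigenvalue of $A_G$, and one recovers classical expanders. By an observation of
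Gromov~\cite{Gro03}, an expander sequence with respect to $X$ gives a space of
bounded geometry that has no coarse embedding into $X$.

A \emph{Hadamard space} is a complete $CAT(0)$ space. Does every Hadamard space
admit expanders? This problem grew out of the works~\cite{Gro03,NS11,MN15}; see
also~\cite{EMN19}. Classical expansion is not sufficient, since there are
Hadamard spaces that contain bi-Lipschitz copies of classical
expanders~\cite{Gro01,Kon12}.

For Banach spaces, the corresponding problem has a positive answer in the
absence of one explicit obstruction. Lafforgue~\cite{Laf09} constructed graphs
that are expanders with respect to every Banach space of nontrivial type, and by
a theorem of Pisier~\cite{Pis73} every other Banach space contains almost
isometric copies of $\ell_1^n$ for all $n$. We prove a theorem of the same form
for Hadamard spaces, with buildings in the role of $\ell_1^n$.

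Fix a finite field $\F$ and an integer $d\ge3$. Let $\B_d(\F)$ consist of all
nonnegative functions $\xi$ on the set of nonzero proper subspaces of $\F^d$
whose support is a chain under inclusion. Define
\begin{equation}\label{eq:building}
d_{\B}(\xi,\eta)^2\eqdef\sum_{W,U}(\xi-\eta)(W)\,(\xi-\eta)(U)
\left(\dim(W\cap U)-\frac{\dim W\cdot\dim U}{d}\right).
\end{equation}
This is the Euclidean cone over the Tits building of $\GL_d(\F)$, and it is a
Hadamard space; see~\cite[II.3.14, II.10A]{BH99}. For example, $\B_3(\F)$ is the
cone over the point--line incidence graph of the projective plane over $\F$, with
edges of length $\pi/3$.

A metric space $Z$ is \emph{finitely representable} in $X$ if every finite subset
of $Z$ embeds into $X$ with bi-Lipschitz distortion arbitrarily close to $1$. As
usual, an embedding may rescale all distances by a common factor.

\begin{theorem}\label{thm:main}
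There is a sequence of $3$-regular graphs $\{G_n\}_{n=1}^\infty$ with
$|V_{G_n}|\to\infty$ such that every Hadamard space $(X,d_X)$ has at least one of
the following two properties.
\begin{enumerate}
\item[(i)] $\sup_{n\in\N}\gamma(G_n,d_X^2)<\infty$.
\item[(ii)] $\B_d(\F)$ is finitely representable in $X$ for every $d\ge3$ and
every finite field $\F$.
\end{enumerate}
\end{theorem}

Thus $X$ admits expanders as soon as a single finite subset of a single building
fails to embed into it almost isometrically. For instance, this is the case if
$X$ omits the cone over the incidence graph of the Fano plane.

Property (ii) can be excluded by standard invariants. Following
Ball~\cite{Bal92}, $X$ has \emph{Markov type} $p\in(1,2]$ if there is $M<\infty$
such that for every symmetric stochastic matrix $A=(a_{ij})_{i,j=1}^N$, all
$x_1,\ldots,x_N\in X$ and all $\tau\in\N$,
\begin{equation}\label{eq:markov}
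\sum_{i,j}(A^\tau)_{ij}\,d_X(x_i,x_j)^p\le M^p\tau\sum_{i,j}a_{ij}\,d_X(x_i,x_j)^p .
\end{equation}
Let $c_2(n;X)\ge1$ be the supremum of the Euclidean distortions of the subsets of
$X$ with at most $n$ points.

\begin{theorem}\label{thm:cor}
There is a universal constant $c>0$ such that the graphs of
Theorem~\ref{thm:main} form an expander sequence with respect to every Hadamard
space $X$ that satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] $c_2(n;X)\le c\log n$ for some $n\in\N$.
\item[(b)] $X$ has Markov type $p$ for some $p\in(1,2]$.
\item[(c)] $\ell_2$ is not finitely representable in $X$.
\end{enumerate}
\end{theorem}

Bourgain's theorem~\cite{Bou85} says that $c_2(n;X)=O(\log n)$ for every metric
space $X$. So a Hadamard space without expanders, if one exists, must be extremal
for Bourgain's theorem for all $n$, up to universal constants.

We emphasize that Theorem~\ref{thm:main} does not solve the existence problem in
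full. There are Hadamard spaces with property (ii), such as the $\ell_2$-sum of
all the spaces $\B_d(\F)$, and we prove nothing about expanders with respect to
them.

Here is the plan of the proof. For an $X$-valued function on
$\F_p^d\otimes\F_p^s$, a nonlinear Efron--Stein inequality bounds the variance by
$d$ times the expected variance along $\ell\otimes\F_p^s$, where $\ell$ is a
random line of $\F_p^d$. Suppose that the factor $d$ can be improved, by however
little, uniformly in $s$. Then the gain multiplies under tensor powers, and the
Cayley graphs generated by pure tensors yield base graphs for a zigzag iteration.
Suppose next that it cannot be improved. Then a limit of nearly extremal
functions attains equality. Its conditional barycenters span a flat cube for each
basis of $\F_p^d$, and these cubes fit together to form the building. This takes
place in a limit of Cartesian powers of $X$. A second rigidity argument shows
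that one factor already contains the building.

\medskip

\noindent{\bf Previous work.}
All classical expanders are expanders with respect to a Hadamard space whose
Izeki--Nayatani invariant is less than $1$. This applies to Hadamard manifolds,
to trees, and to Bruhat--Tits buildings of a fixed dimension;
see~\cite{IN05,NS11,IKN12}. Mendel and Naor~\cite{MN15} found the first Hadamard
space that admits expanders although some classical expanders fail for it. Their
method was developed further by Eskenazis, Mendel and Naor~\cite{EMN26}. The same
three authors proved in~\cite{EMN19} that some metric spaces embed coarsely into
no Hadamard space, using examples of unbounded geometry.

The method of~\cite{MN15} combines the zigzag product of Reingold, Vadhan and
Wigderson~\cite{RVW02} with the nonlinear spectral calculus of~\cite{MN14,MN13}.
It reduces the existence of expanders to that of one sufficiently good base
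graph, which in~\cite{MN15} comes from $L_1$ embeddings of small subsets of the
target. To start this method from $n$-vertex graphs of bounded degree one needs a
bound of the form $\gamma=o(\log n)$. That covers spaces with
$c_2(n;X)=o(\sqrt{\log n})$. It does not cover Markov type $p$, even for $p=2$,
because Markov type gives only $\gamma=O((\log n)^{2/p})$.

We use this reduction, and we obtain one sequence for all targets by a variant of
the diagonal argument of~\cite{MN14}. The idea that a type inequality either
improves under tensorization or has an extremal configuration goes back
to~\cite{Pis73} and, for metric spaces, to Bourgain, Milman and
Wolfson~\cite{BMW86}. Our version of the Efron--Stein inequality~\cite{ES81} is a
barycentric form of Enflo's cube inequality~\cite{Enf69}. The union of cubes in
Section~\ref{sec:equality} is the orthoscheme complex of Brady and
McCammond~\cite{BM10}; for its relation to buildings see~\cite{HKS16}.

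\medskip

\noindent{\bf Roadmap.}
Section~\ref{sec:prelim} recalls the tools that we use and states three
propositions. Section~\ref{sec:proofs} derives Theorem~\ref{thm:main} and
Theorem~\ref{thm:cor} from them. The propositions are proved in the remaining
sections: Section~\ref{sec:base} constructs the base graphs,
Section~\ref{sec:equality} treats the case of equality, and
Section~\ref{sec:inside} finds classical expanders inside $\B_d(\F_2)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and absolute spectral gaps}

A $D$-regular graph on a finite set is a symmetric matrix with nonnegative
integer entries whose rows sum to $D$. Dividing it by $D=\deg(G)$ gives $A_G$.
Let $\gamma_+(G,d_X^2)$ be the infimum of all $\gamma_+>0$ such that all
$f,g:V_G\to X$ satisfy
\[
\frac{1}{|V_G|^2}\sum_{u,v\in V_G}d_X(f(u),g(v))^2\le
\frac{\gamma_+}{|V_G|}\sum_{u,v\in V_G}(A_G)_{uv}\,d_X(f(u),g(v))^2 .
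\]
Taking $f=g$ shows that $\gamma(G,d_X^2)\le\gamma_+(G,d_X^2)$. If $G$ is connected
and has a loop at every vertex, then its bipartite double cover is connected. In
that case the triangle inequality gives $\gamma_+(G,d_X^2)<\infty$ for every
metric space $X$.

\subsection{Operations on graphs}

The following theorem collects the results of Mendel and Naor that we need.
Assertion (1) is from~\cite{MN13}, and assertions (2) and (3) are
from~\cite{MN14}. The graph in (4) is obtained by a zigzag product and a
replacement product with cycles, as in~\cite{MN14,MN15}.

\begin{theorem}\label{thm:tools}
There is a universal constant $K\ge1$ with the following property. Let $G$ be a
$D$-regular graph and let $X$ be a Hadamard space. The graphs below do not depend
on $X$.
\begin{enumerate}
\item For $\kappa\in\N$, the Ces\`aro average $\A_\kappa(G)$, which is the
$\kappa D^{\kappa-1}$-regular graph on $V_G$ with normalized adjacency matrix
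$\frac1\kappa\sum_{i=0}^{\kappa-1}A_G^i$, satisfies
\[
\gamma_+(\A_\kappa(G),d_X^2)\le K\max\left\{1,\frac{\gamma_+(G,d_X^2)}{\kappa}\right\}.
\]
\item For every integer $N\ge D$ there is an $N$-regular graph $\C_N(G)$ on $V_G$
such that $\gamma_+(\C_N(G),d_X^2)\le2\gamma_+(G,d_X^2)$.
\item If $B$ is a regular graph with $D$ vertices, then the zigzag product
$G\oz B$ is $\deg(B)^2$-regular, has $D|V_G|$ vertices, and satisfies
\[
\gamma_+(G\oz B,d_X^2)\le\gamma_+(G,d_X^2)\,\gamma_+(B,d_X^2)^2 .
\]
\item If $D\ge3$, there is a $3$-regular graph $G^*$ with $9D|V_G|$ vertices such
that $\gamma_+(G^*,d_X^2)\le C_D\gamma_+(G,d_X^2)$, where $C_D$ depends only on
$D$.
\end{enumerate}
\end{theorem}

\subsection{Projections and barycenters}

Let $(Y,d_Y)$ be a Hadamard space. The facts in this subsection can be found
in~\cite[Sections~2 and~4]{Stu03}. Reshetnyak's inequality states that all
$x_1,x_2,x_3,x_4\in Y$ satisfy
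\begin{multline}\label{eq:quad}
d_Y(x_1,x_3)^2+d_Y(x_2,x_4)^2\\
\le d_Y(x_2,x_3)^2+d_Y(x_4,x_1)^2+2d_Y(x_1,x_2)\,d_Y(x_3,x_4).
\end{multline}
If $C\subseteq Y$ is nonempty, closed and convex, then each $x\in Y$ has a unique
nearest point $Px\in C$, and
\begin{equation}\label{eq:proj}
\forall\,z\in C,\qquad d_Y(x,z)^2\ge d_Y(x,Px)^2+d_Y(Px,z)^2 .
\end{equation}
For a finitely supported probability measure $\mu$ on $Y$, the function
$z\mapsto\int d_Y(z,x)^2d\mu(x)$ has a unique minimizer $\beta(\mu)$, the
barycenter of $\mu$. The minimum is denoted $\Var(\mu)$, and the value at any $z$
is at least $\Var(\mu)+d_Y(z,\beta(\mu))^2$. Applying this twice gives
\begin{equation}\label{eq:variance}
\iint d_Y(x,z)^2d\mu(x)d\nu(z)\ge\Var(\mu)+\Var(\nu)+d_Y(\beta(\mu),\beta(\nu))^2 .
\end{equation}
Rescalings, finite $\ell_2$-products and pointed ultralimits of Hadamard spaces are
Hadamard spaces; for ultralimits see~\cite[II.3.10]{BH99}. In an
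$\ell_2$-product, barycenters are computed coordinatewise.

\subsection{Apartments}\label{sec:apartments}

A basis $e_1,\ldots,e_d$ of $\F^d$ is \emph{adapted} to a family of subspaces if
each member of the family is spanned by a subset of the basis. It is classical
that any two chains of subspaces have a common adapted basis. Given a basis
adapted to $W$, let $\1_W\in\{0,1\}^d$ be the indicator of $\{i:e_i\in W\}$. If the
basis is also adapted to $U$, then $\1_W\cdot\1_U=\dim(W\cap U)$.

Consequently, in a basis adapted to the supports of $\xi,\eta\in\B_d(\F)$, the
distance $d_\B(\xi,\eta)$ is the Euclidean length of the orthogonal projection of
$\sum_W(\xi-\eta)(W)\1_W$ onto the hyperplane $\{x\in\R^d:\sum_ix_i=0\}$. The
points whose support is adapted to a fixed basis form an isometric copy of this
hyperplane.

\subsection{Efron--Stein constants}

Fix a prime $p$ and a Hadamard space $X$. Let $V$ be a finite vector space over
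$\F_p$. For $f:V\to X$ and a subspace $U\subseteq V$, define
\[
h_f(U)\eqdef\min_g\frac1{|V|}\sum_{x\in V}d_X(f(x),g(x))^2,
\]
where $g:V\to X$ ranges over the functions that are constant on the cosets of $U$.
Thus $h_f(U)$ is the average, over these cosets, of the variance of $f$ on the
coset.

\begin{definition}\label{def:theta}
For $d\in\N$, let $\theta_{p,d}(X)$ be the least $\theta\ge0$ such that for every
$s\in\N$ and every $f:\F_p^d\otimes\F_p^s\to X$,
\[
h_f\big(\F_p^d\otimes\F_p^s\big)\le\theta d\cdot\E_\ell\,h_f\big(\ell\otimes\F_p^s\big).
\]
Here $\ell$ is a uniformly random line, i.e., one-dimensional subspace, of
$\F_p^d$.
\end{definition}

The next lemma and proposition are proved in Section~\ref{sec:base}.

\begin{lemma}\label{lem:theta}
We have $\theta_{p,d}(X)\le1$. If $d$ divides $d'$ then
$\theta_{p,d'}(X)\le\theta_{p,d}(X)$.
\end{lemma}

For an integer $k\ge2$, let $\X_k$ be the class of Hadamard spaces $X$ such that
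$\theta_{p,k!}(X)\le1-1/k$ for some prime $p\le k$. By Lemma~\ref{lem:theta} these
classes increase with $k$, and their union consists of the spaces for which some
$\theta_{p,d}(X)$ is less than $1$.

\begin{proposition}\label{prop:base}
For every $k\ge2$ there are connected regular graphs $\{B_{k,j}\}_{j=1}^\infty$,
with a loop at every vertex, such that
\[
\lim_{j\to\infty}|V_{B_{k,j}}|=\infty,\qquad
\lim_{j\to\infty}\frac{\log\deg(B_{k,j+1})}{\log|V_{B_{k,j}}|}=0,
\]
and $\gamma_+(B_{k,j},d_X^2)\le K$ for all $j\in\N$ and all $X\in\X_k$. Here $K$ is
the constant of Theorem~\ref{thm:tools}.
\end{proposition}

The main geometric step is the following proposition, which is proved in
Section~\ref{sec:equality}.

\begin{proposition}\label{prop:equality}
Let $p$ be a prime, let $d\ge3$, and let $X$ be a Hadamard space with
$\theta_{p,d}(X)=1$. Then $\B_d(\F_p)$ is finitely representable in $X$.
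\end{proposition}

\subsection{An auxiliary expander sequence}\label{sec:Hm}

For $m\ge8$ put $R_m=\F_2[t]/(t^m)$. Let $H_m$ be the Cayley graph of
$\SL_3(R_m)$ with respect to the twelve involutions
\[
S\eqdef\{I+E_{ij},\ I+tE_{ij}:\ i\ne j\},
\]
where $E_{ij}$ are the matrix units and $g$ is joined to $gs$ for $s\in S$. Then
$|V_{H_m}|\le2^{9m}$.

The same matrices generate $\SL_3(\F_2[t])$, which maps onto $\SL_3(R_m)$. This
group is a lattice in $\SL_3(\F_2(\!(1/t)\!))$, so it has Kazhdan's property (T);
see~\cite{BHV08}. Hence
\begin{equation}\label{eq:lambda}
\lambda\eqdef\inf_{m\ge8}\big(1-\lambda_2(H_m)\big)>0 .
\end{equation}
In Section~\ref{sec:inside} we show that these classical expanders are very poor
expanders with respect to buildings.

\begin{proposition}\label{prop:inside}
Let $m\ge8$. If $\B_{3m}(\F_2)$ is finitely representable in a metric space $X$,
then $\gamma(H_m,d_X^2)\ge m^2/36$.
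\end{proposition}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:cor}}\label{sec:proofs}

In this section we take Lemma~\ref{lem:theta} and
Propositions~\ref{prop:base}, \ref{prop:equality} and~\ref{prop:inside} for granted.

\subsection{A stronger theorem}

Both theorems follow from the next statement.

\begin{theorem}\label{thm:strong}
There is a sequence of $3$-regular graphs $\{G_n\}_{n=1}^\infty$ with
$|V_{G_n}|\to\infty$ such that $\sup_n\gamma_+(G_n,d_X^2)<\infty$ whenever $X$ is a
Hadamard space with $\theta_{p,d}(X)<1$ for some prime $p$ and some $d\in\N$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the graphs of Theorem~\ref{thm:strong}. If (i) fails, then
$\theta_{p,d}(X)=1$ for all $p$ and $d$. By Proposition~\ref{prop:equality}, all
the spaces $\B_d(\F_p)$ are finitely representable in $X$. Now let $\F$ have $p^e$
elements. Regarding subspaces of $\F^d$ as subspaces of $\F_p^{de}$ multiplies all
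dimensions by $e$. By~\eqref{eq:building}, this embeds $\B_d(\F)$ into
$\B_{de}(\F_p)$ with all distances multiplied by $\sqrt e$. So (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cor}]
We show that each of the three conditions excludes property (ii) of
Theorem~\ref{thm:main}. For (c) this holds because $\B_d(\F)$ contains
$\R^{d-1}$ isometrically. For (a) and (b), by Proposition~\ref{prop:inside} it
suffices to find one $m\ge8$ with
\begin{equation}\label{eq:goal}
\gamma(H_m,d_X^2)<\frac{m^2}{36}.
\end{equation}

Assume (a) with $c=\sqrt\lambda/100$, and put $m=\lfloor(\log_2n)/9\rfloor$. Since
$c\log n\ge1$ and $\lambda\le2$, we have $\log n\ge70$. Hence $m\ge8$ and
$\log n\le8m$. The image of any $f:V_{H_m}\to X$ has at most $n$ points. Embedding
it into Hilbert space and using~\eqref{eq:lambda}, we get
\[
\gamma(H_m,d_X^2)\le\frac{c_2(n;X)^2}{\lambda}\le\frac{64c^2m^2}{\lambda}<\frac{m^2}{36}.
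\]

Now assume (b). Fix $m\ge8$ and $f:V_{H_m}\to X$. Write $N=|V_{H_m}|$ and
\[
\mathcal E\eqdef\frac1N\sum_{u,v}(A_{H_m})_{uv}\,d_X(f(u),f(v))^2 .
\]
Let $A=(I+A_{H_m})/2$ and $\tau=\lceil2\lambda^{-1}\log(2N)\rceil$. The nontrivial
eigenvalues of $A$ lie in $[0,1-\lambda/2]$, so every entry of $A^\tau$ is at least
$1/(2N)$. By~\eqref{eq:markov} and Jensen's inequality,
\[
\frac1{N^2}\sum_{u,v}d_X(f(u),f(v))^p\le M^p\tau\,\mathcal E^{p/2}.
\]
There is therefore a vertex $v_0$ for which the function
$\varphi(u)=d_X(f(u),f(v_0))$ has mean at most $M\tau^{1/p}\sqrt{\mathcal E}$. Since
$|\varphi(u)-\varphi(v)|\le d_X(f(u),f(v))$, it follows from~\eqref{eq:lambda} that
the variance of $\varphi$ is at most $\mathcal E/(2\lambda)$. Hence
\[
\frac1{N^2}\sum_{u,v}d_X(f(u),f(v))^2\le\frac4N\sum_u\varphi(u)^2
\le\left(4M^2\tau^{2/p}+\frac2\lambda\right)\mathcal E .
\]
As $\tau=O(m)$ and $p>1$, this proves~\eqref{eq:goal} for all large $m$.
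\end{proof}

\begin{remark}
The proof for (a) applies with Hilbert space replaced by any metric space $Z$ for
which $\sup_m\gamma(H_m,d_Z^2)<\infty$, with $c$ depending on $Z$.
By~\cite{Laf09,dlS19} this includes every Banach space of nontrivial type.
\end{remark}

\begin{remark}
Condition (c) holds if $X$ has finite geometric dimension $n$, and in particular for
the cones over graphs considered in~\cite{Gro01,Kon12,MN15}. Indeed,
by~\cite[Theorem~1.3]{CL10} bounded subsets of such an $X$ satisfy Jung's inequality
with the constant of $\R^n$. This passes to finite subsets of ultralimits of
rescalings of $X$. If (c) failed, such an ultralimit would contain $\R^{n+1}$ as a
closed convex subset. By~\eqref{eq:proj}, a regular simplex in this subset would have
its Euclidean circumradius, which is a contradiction.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:strong}}

Put $\kappa=\lceil2K^3\rceil$. Call a pair of regular graphs $(B,B')$
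\emph{admissible} if $\kappa\deg(B')^{2\kappa}\le|V_B|$. By
Proposition~\ref{prop:base}, for each $k\ge2$ there is $j_k$ such that
$(B_{k,j},B_{k,j+1})$ is admissible for all $j\ge j_k$. Next choose $J_k\ge j_k$ so
large that $(B_{k,J_k},B_{k+1,j_{k+1}})$ is admissible. Relabel the list
\[
B_{2,j_2},\ldots,B_{2,J_2},\ B_{3,j_3},\ldots,B_{3,J_3},\ B_{4,j_4},\ldots
\]
as $B_1,B_2,\ldots$. Every pair $(B_i,B_{i+1})$ is admissible.

For $n\in\N$ define graphs $F_{n,n},F_{n,n-1},\ldots,F_{n,1}$ by $F_{n,n}=B_n$ and
\[
F_{n,i}\eqdef\C_{|V_{B_i}|}\big(\A_\kappa(F_{n,i+1})\big)\oz B_i .
\]
This is well defined: inductively $\deg(F_{n,i+1})\le\deg(B_{i+1})^2$, so by
admissibility the degree of $\A_\kappa(F_{n,i+1})$ is at most $|V_{B_i}|$. For
$n\ge2$ the graph $F_{n,1}$ is $\deg(B_1)^2$-regular and has at least $|V_{B_n}|$
vertices. Set $G_n\eqdef F_{n+1,1}^*$. These graphs are $3$-regular and
$|V_{G_n}|\to\infty$.

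By Theorem~\ref{thm:tools}, every Hadamard space $X$ satisfies
\begin{equation}\label{eq:recursion}
\gamma_+(F_{n,i},d_X^2)\le
2K\max\left\{1,\frac{\gamma_+(F_{n,i+1},d_X^2)}{\kappa}\right\}\gamma_+(B_i,d_X^2)^2 .
\end{equation}
Each $\gamma_+(B_i,d_X^2)$ is finite, because $B_i$ is connected and has a loop at
every vertex. Hence each $\gamma_+(F_{n,i},d_X^2)$ is finite.

Suppose that some $\theta_{p,d}(X)$ is less than $1$. Then $X\in\X_k$ for all large
$k$, so there is $i_0$ with $\gamma_+(B_i,d_X^2)\le K$ for all $i\ge i_0$. Since
$K\le2K^3\le\kappa$, downward induction on $i$ in~\eqref{eq:recursion} gives
$\gamma_+(F_{n,i},d_X^2)\le\kappa$ whenever $n\ge i\ge i_0$. Apply
\eqref{eq:recursion} another $i_0-1$ times. The graphs $B_1,\ldots,B_{i_0-1}$ do not
depend on $n$, so $\sup_n\gamma_+(F_{n,1},d_X^2)<\infty$. Assertion (4) of
Theorem~\ref{thm:tools} completes the proof.\qed

\section{Base graphs from a strict Efron--Stein inequality}\label{sec:base}

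\subsection{The Efron--Stein inequality}

We begin with two inequalities for a single projection. Their error terms will be
used in Section~\ref{sec:equality}.

\begin{lemma}\label{lem:firm}
Let $P$ be the projection onto a nonempty closed convex subset of a Hadamard space
$Y$. For $x,z\in Y$ write $a=d_Y(x,Px)$ and $b=d_Y(z,Pz)$. Then
\begin{align}
d_Y(x,Pz)^2&\le d_Y(x,z)^2+a^2-(a-b)^2,\label{eq:firm1}\\
d_Y(Px,Pz)^2&\le d_Y(x,z)^2-(a-b)^2.\label{eq:firm2}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{eq:quad} for the quadruple $(x,Px,Pz,z)$,
\[
d_Y(x,Pz)^2+d_Y(z,Px)^2\le d_Y(Px,Pz)^2+d_Y(x,z)^2+2ab .
\]
By~\eqref{eq:proj} we have $d_Y(z,Px)^2\ge b^2+d_Y(Px,Pz)^2$, which
gives~\eqref{eq:firm1}. Again by~\eqref{eq:proj},
$d_Y(x,Pz)^2\ge a^2+d_Y(Px,Pz)^2$. Together with~\eqref{eq:firm1} this
gives~\eqref{eq:firm2}.
\end{proof}

\begin{definition}
Let $V$ be a finite vector space. A \emph{projection system} in a Hadamard space $Y$
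assigns to each subspace $W\subseteq V$ a nonempty closed convex set
$C_W\subseteq Y$, with projection $P_W$, so that $C_{\{0\}}=Y$ and, for all
$W,W'$,
\[
C_{W+W'}\subseteq C_W\qquad\text{and}\qquad P_W(C_{W'})\subseteq C_{W+W'} .
\]
\end{definition}

Given a projection system and $y\in Y$, write $h(W)=d_Y(y,C_W)^2$. Apply
\eqref{eq:firm1} with $P=P_W$, $x=y$ and $z=P_{W'}y$. Since $Pz\in C_{W+W'}$, we get
\begin{multline}\label{eq:ES}
h(W+W')\le d_Y(y,P_WP_{W'}y)^2\\
\le h(W)+h(W')-\left(\sqrt{h(W)}-d_Y(P_{W'}y,P_WP_{W'}y)\right)^2 .
\end{multline}

The basic example is the space $Y=X^V$ with
$d_Y(f,g)^2=|V|^{-1}\sum_{x\in V}d_X(f(x),g(x))^2$. The group $V$ acts on it
isometrically by translations. Let $C_W$ be the fixed point set of $W$. It is
invariant under all translations, so $P_W$ commutes with them. Therefore $P_W$ maps
$C_{W'}$ into $C_W\cap C_{W'}=C_{W+W'}$, and we have a projection system. For $y=f$
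we have $h=h_f$, so~\eqref{eq:ES} yields the Efron--Stein inequality
\begin{equation}\label{eq:subadd}
h_f(W+W')\le h_f(W)+h_f(W').
\end{equation}

We also record a local form of Definition~\ref{def:theta}. Let
$\iota:\F_p^d\otimes\F_p^s\to V$ be linear and injective, and let $f:V\to X$.
Applying the definition on each coset of the image of $\iota$ and averaging gives
\begin{equation}\label{eq:local}
h_f\big(\iota(\F_p^d\otimes\F_p^s)\big)\le
\theta_{p,d}(X)\,d\cdot\E_\ell\,h_f\big(\iota(\ell\otimes\F_p^s)\big).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:theta}]
Suppose that $d$ divides $d'$ and let $f:\F_p^{d'}\otimes\F_p^s\to X$. Split a
uniformly random ordered basis of $\F_p^{d'}$ into $d'/d$ consecutive blocks of size
$d$, with spans $W_1,\ldots,W_{d'/d}$. By~\eqref{eq:subadd} and~\eqref{eq:local},
\[
h_f\big(\F_p^{d'}\otimes\F_p^s\big)\le\sum_{i=1}^{d'/d}h_f\big(W_i\otimes\F_p^s\big)
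\le\theta_{p,d}(X)\,d\sum_{i=1}^{d'/d}\E_{\ell\subseteq W_i}h_f\big(\ell\otimes\F_p^s\big).
\]
A random line in the random subspace $W_i$ is a uniformly random line of
$\F_p^{d'}$. Averaging over the basis gives $\theta_{p,d'}(X)\le\theta_{p,d}(X)$.
The first assertion follows because $\theta_{p,1}(X)\le1$ trivially.
\end{proof}

\subsection{Pure tensors}

Let $T_{p,d,j}$ be the Cayley graph of $(\F_p^d)^{\otimes j}$ with respect to the
symmetric multiset
\[
\big\{c\,u_1\otimes\cdots\otimes u_j:\ c\in\F_p,\ u_1,\ldots,u_j\in\F_p^d\smallsetminus\{0\}\big\}.
\]
It is connected, and its degree is at most $p^{dj+1}$.

\begin{lemma}\label{lem:tensor}
Every Hadamard space $X$ satisfies
$\gamma(T_{p,d,j},d_X^2)\le2\,(\theta_{p,d}(X)\,d)^j$.
\end{lemma}

\begin{proof}
Write $V=(\F_p^d)^{\otimes j}$ and $\theta=\theta_{p,d}(X)$, and fix $f:V\to X$. Let
$u_1,\ldots,u_j$ be independent uniformly random nonzero vectors in $\F_p^d$. For
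$0\le i\le j$ put
\[
U_i\eqdef u_1\otimes\cdots\otimes u_i\otimes(\F_p^d)^{\otimes(j-i)} .
\]
For $i<j$, inequality~\eqref{eq:local} with $s=d^{j-i-1}$ gives
$h_f(U_i)\le\theta d\,\E_{u_{i+1}}h_f(U_{i+1})$. Hence
$h_f(V)\le(\theta d)^j\,\E\,h_f(U_j)$. The subspace $U_j$ is spanned by
$w=u_1\otimes\cdots\otimes u_j$. Applying~\eqref{eq:variance} with $\mu=\nu$ on each
of its cosets gives
\[
h_f(U_j)\le\tfrac12\,\E_{x\in V,\,c\in\F_p}\,d_X(f(x),f(x+cw))^2 .
\]
Finally, the triangle inequality through the barycenter of $f$ shows that the left
hand side of~\eqref{eq:gamma} is at most $4h_f(V)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:base}}

Fix $k\ge2$ and $j\in\N$. Put $d=k!$, $\rho=(1-1/k)d\ge1$ and $n=2^{d^j}$. We first
transfer the graphs $T_{p,d,j}$, for all primes $p\le k$, to the common vertex set
$\{1,\ldots,n\}$.

Choose a quotient $V'$ of the vector space $(\F_p^d)^{\otimes j}$ with
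$n\le|V'|<pn$. The images of the generators of $T_{p,d,j}$ define a connected Cayley
graph $T'$ of $V'$ with the same degree $D$. Lifting functions shows that
$\gamma(T',d_X^2)\le\gamma(T_{p,d,j},d_X^2)$. Choose a surjection
$\sigma:V'\to\{1,\ldots,n\}$ whose fibers have at most $p$ elements. Identify the
vertices in each fiber, adding up the corresponding entries of the adjacency matrix,
and then add loops to obtain a connected $pD$-regular graph $Q_p$. For
$f:\{1,\ldots,n\}\to X$ we have
\begin{align*}
\frac1{n^2}\sum_{a,b}d_X(f(a),f(b))^2
&\le\frac1{n^2}\sum_{x,y\in V'}d_X(f(\sigma x),f(\sigma y))^2\\
&\le\frac{|V'|\,\gamma(T',d_X^2)}{n^2}\sum_{x,y\in V'}(A_{T'})_{xy}\,d_X(f(\sigma x),f(\sigma y))^2\\
&\le\frac{p^2\gamma(T',d_X^2)}{n}\sum_{a,b}(A_{Q_p})_{ab}\,d_X(f(a),f(b))^2 .
\end{align*}
By Lemma~\ref{lem:tensor}, each $X\in\X_k$ therefore has a prime $p\le k$ for which
\begin{equation}\label{eq:Qp}
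\gamma(Q_p,d_X^2)\le2k^2\rho^j .
\end{equation}

Let $r\le k-1$ be the number of primes up to $k$. Let $Q$ be the graph of degree
$(r+1)\prod_{p\le k}\deg(Q_p)$ with
\[
A_Q=\frac1{r+1}\Big(I+\sum_{p\le k}A_{Q_p}\Big).
\]
Then $Q$ is connected and $\log\deg(Q)=O_k(j)$. Take $X\in\X_k$, a prime $p$ as
in~\eqref{eq:Qp}, and $f,g:\{1,\ldots,n\}\to X$. Write
\[
e_0=\frac1n\sum_ad_X(f(a),g(a))^2,\qquad
e_1=\frac1n\sum_{a,b}(A_{Q_p})_{ab}\,d_X(f(a),g(b))^2 .
\]
Two applications of the triangle inequality give
\[
\frac1{n^2}\sum_{a,b}d_X(f(a),g(b))^2\le2\gamma(Q_p,d_X^2)(2e_1+2e_0)+2e_0
\le10k^2\rho^j(e_0+e_1).
\]
Hence $\gamma_+(Q,d_X^2)\le10k^3\rho^j$.

Define $B_{k,j}\eqdef\A_{\kappa_j}(Q)$, where $\kappa_j=\lceil10k^3\rho^j\rceil$. This
graph is connected and has a loop at every vertex. By Theorem~\ref{thm:tools},
$\gamma_+(B_{k,j},d_X^2)\le K$ for all $X\in\X_k$. Moreover,
$\log_2|V_{B_{k,j}}|=d^j$, while $\log\deg(B_{k,j+1})=O_k(j\rho^j)=o(d^j)$ because
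$\rho<d$.\qed

\section{The case of equality}\label{sec:equality}

Here we prove Proposition~\ref{prop:equality}. Fix a prime $p$, an integer $d\ge3$,
and a Hadamard space $X$ with $\theta_{p,d}(X)=1$. Let $\Lat$ be the set of all
subspaces of $\F_p^d$. We write $0$ for the zero subspace.

\subsection{An extremal configuration}

For each $n\ge2$ choose $s_n\in\N$ and a function $f_n:V_n\to X$, where
$V_n=\F_p^d\otimes\F_p^{s_n}$, such that
\[
h_{f_n}(V_n)>\left(1-\frac1n\right)d\cdot\E_\ell\,h_{f_n}\big(\ell\otimes\F_p^{s_n}\big).
\]
The expectation is positive, since otherwise $h_{f_n}(V_n)=0$ by
Lemma~\ref{lem:theta}. Let $Y_n$ be the space $X^{V_n}$, rescaled so that this
expectation becomes $1$. For $W\in\Lat$, let $C^n_W\subseteq Y_n$ be the fixed point
set of $W\otimes\F_p^{s_n}$, with projection $P_W^n$. These sets form a projection
system, and all of them lie within distance $\sqrt d$ of $f_n$.

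Fix a free ultrafilter, let $(Y,y)$ be the ultralimit of the pointed spaces
$(Y_n,f_n)$, and let $C_W\subseteq Y$ be the ultralimit of the sets $C_W^n$. This set
is nonempty, complete and geodesic, hence closed and convex. If $z=\lim z_n$, then
$\lim P^n_Wz_n$ is a nearest point to $z$ in $C_W$, so it equals $P_Wz$. It follows
that $(C_W)_{W\in\Lat}$ is a projection system in $Y$. Put
\[
b_W\eqdef P_Wy,\qquad h(W)\eqdef d_Y(y,b_W)^2 .
\]
By construction $\E_\ell h(\ell)=1$ and $h(\F_p^d)=d$.

\begin{lemma}\label{lem:dim}
We have $h(W)=\dim W$ for all $W\in\Lat$. If $W\cap W'=0$ then
\begin{equation}\label{eq:step}
P_Wb_{W'}=b_{W+W'}\qquad\text{and}\qquad d_Y(b_{W'},b_{W+W'})^2=\dim W .
\end{equation}
\end{lemma}

\begin{proof}
If $\ell_1,\ldots,\ell_d$ are lines that span $\F_p^d$, then $\sum_ih(\ell_i)\ge d$
by~\eqref{eq:ES}. The average of this sum over all such tuples is $d$, so equality
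holds for each tuple. Given two lines, there is a hyperplane that contains neither.
Completing each of them by the same basis of that hyperplane shows that $h$ takes the
same value on both. Thus $h(\ell)=1$ for every line $\ell$.

By~\eqref{eq:ES} we now get $h(W)\le\dim W$. If $W''$ is a complement of $W$, then
$d\le h(W)+h(W'')\le h(W)+d-\dim W$. Hence $h(W)=\dim W$.

If $W\cap W'=0$ then $h(W+W')=h(W)+h(W')$. So both inequalities in~\eqref{eq:ES} are
equalities, and the subtracted square vanishes. The first equality says that
$P_Wb_{W'}$ is the point of $C_{W+W'}$ nearest to $y$. The vanishing of the square then
gives the distance in~\eqref{eq:step}.
\end{proof}

\subsection{Flat cubes}

For a probability measure $\mu$ on $\Lat$, let $b_\mu\in Y$ be the barycenter of the
image of $\mu$ under $W\mapsto b_W$. Call two probability measures on $\Lat$
\emph{compatible} if some basis of $\F_p^d$ is adapted to both of their supports.

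\begin{lemma}\label{lem:flat}
If $\mu$ and $\nu$ are compatible, then
\begin{equation}\label{eq:flat}
d_Y(b_\mu,b_\nu)^2=\sum_{W,U\in\Lat}(\mu-\nu)(W)\,(\mu-\nu)(U)\dim(W\cap U),
\end{equation}
and equality holds in~\eqref{eq:variance} for the images of $\mu$ and $\nu$ in $Y$.
\end{lemma}

\begin{proof}
Fix an adapted basis $e_1,\ldots,e_d$. All subspaces in this proof are spanned by
subsets of it. We use the vectors $\1_W\in\{0,1\}^d$ of Section~\ref{sec:apartments}.

By~\eqref{eq:step}, $d_Y(b_W,b_U)^2=\dim U-\dim W$ when $W\subseteq U$. For general $W$
and $U$, apply~\eqref{eq:quad} to $(b_{W\cap U},b_W,b_{W+U},b_U)$. The four sides and one
diagonal of this quadrilateral join nested subspaces, and we obtain
\begin{equation}\label{eq:upper}
d_Y(b_W,b_U)\le\|\1_W-\1_U\|_2 .
\end{equation}

Next we construct a $1$-Lipschitz map in the opposite direction. For $z\in Y$ set
$z_0=z$ and $z_i=P_{\F_pe_i}z_{i-1}$ for $i=1,\ldots,d$. Define $\Phi:Y\to\R^d$ by
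\[
\Phi(z)\eqdef\big(1-d_Y(z_{i-1},z_i)\big)_{i=1}^d .
\]
For $z,z'\in Y$, inequality~\eqref{eq:firm2} gives
\[
\big(\Phi(z)_i-\Phi(z')_i\big)^2\le d_Y(z_{i-1},z'_{i-1})^2-d_Y(z_i,z_i')^2 .
\]
Summing over $i$ shows that $\Phi$ is $1$-Lipschitz. Take $z=b_W$. By induction,
$z_i=b_{W+\mathrm{span}(e_1,\ldots,e_i)}$. Indeed, if $e_i\in W$ then
$z_{i-1}\in C_{\F_pe_i}$ and the $i$th projection does not move it. If $e_i\notin W$
then~\eqref{eq:step} applies, and the $i$th projection moves it a distance $1$. Hence
$\Phi(b_W)=\1_W$. In particular, \eqref{eq:upper} is an equality.

Let $\bar\mu\in\R^d$ and $v(\mu)$ be the Euclidean mean and variance of $\1_W$ when $W$
has law $\mu$. Let $v_Y(\mu)$ be the variance of $b_W$ in $Y$. Since $\Phi$ is
$1$-Lipschitz,
\begin{equation}\label{eq:lowervar}
v_Y(\mu)\ge\sum_W\mu(W)\|\Phi(b_\mu)-\1_W\|_2^2=v(\mu)+\|\Phi(b_\mu)-\bar\mu\|_2^2 .
\end{equation}
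Because~\eqref{eq:upper} is an equality, inequality~\eqref{eq:variance} for the images
of $\mu$ and $\nu$ reads
\begin{equation}\label{eq:uppervar}
v(\mu)+v(\nu)+\|\bar\mu-\bar\nu\|_2^2\ge v_Y(\mu)+v_Y(\nu)+d_Y(b_\mu,b_\nu)^2 .
\end{equation}
Taking $\nu=\mu$ here gives $v_Y(\mu)\le v(\mu)$. By~\eqref{eq:lowervar} it follows that
$v_Y(\mu)=v(\mu)$ and $\Phi(b_\mu)=\bar\mu$, and the same holds for $\nu$. Now
\eqref{eq:uppervar} gives $d_Y(b_\mu,b_\nu)\le\|\bar\mu-\bar\nu\|_2$. The reverse
inequality holds because $\Phi$ is $1$-Lipschitz. This proves~\eqref{eq:flat} and shows
that~\eqref{eq:uppervar} is an equality.
\end{proof}

\subsection{From powers of $X$ to $X$}

Let $\Sigma\subseteq\B_d(\F_p)$ be a finite set that we wish to embed into $X$. After
multiplying its elements by a small positive constant, which only rescales the metric,
we may assume that $\sum_W\xi(W)\le1/2$ for all $\xi\in\Sigma$. Extend each
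$\xi\in\Sigma$ to a probability measure $\mu_\xi$ on $\Lat$ by setting
\[
\mu_\xi(\F_p^d)=\frac12-\sum_W\xi(W)\frac{\dim W}{d},\qquad
\mu_\xi(0)=\frac12-\sum_W\xi(W)\left(1-\frac{\dim W}{d}\right).
\]
Each $\mu_\xi$ is supported on a chain, so any two of them are compatible. Moreover,
\begin{equation}\label{eq:mean}
\forall\,\xi\in\Sigma,\qquad\sum_{W\in\Lat}\mu_\xi(W)\dim W=\frac d2 .
\end{equation}
Let $T$ be the finite set consisting of the measures $\mu_\xi$ for $\xi\in\Sigma$ and the
measures $(\delta_W+\delta_U)/2$ for $W,U\in\Lat$. We identify $W$ with $\delta_W$, so
that $\Lat\subseteq T$.

Every map $z:\Lat\to X$ extends to $T$ by taking barycenters, and thus defines a matrix
$\Delta_z=(d_X(z_\mu,z_\nu)^2)_{\mu,\nu\in T}$. Let $\D\subseteq[0,\infty)^{T\times T}$ be
the closure of the set of all nonnegative multiples of such matrices. If $\Delta\in\D$
then $\sqrt\Delta$ is a pseudometric on $T$. By~\eqref{eq:variance}, it also satisfies for
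all $\mu,\nu\in T$ the linear inequality
\begin{equation}\label{eq:linear}
\sum_{W,U}\mu(W)\nu(U)\Delta(W,U)\ge
\sum_W\mu(W)\Delta(\mu,W)+\sum_U\nu(U)\Delta(\nu,U)+\Delta(\mu,\nu).
\end{equation}
The elements of $\D$ whose entries sum to $1$ form a compact set. Its convex hull is
compact and does not contain the zero matrix. Hence the convex hull of $\D$, which is the
cone over that set, is closed.

Put $\Delta^*(\mu,\nu)=d_Y(b_\mu,b_\nu)^2$. The analogous matrix for the points
$P^n_Wf_n\in Y_n$ is a sum of elements of $\D$, one for each coordinate of $X^{V_n}$,
because barycenters are computed coordinatewise. An ultralimit of barycenters minimizes
the limiting sum of squared distances, so it is the barycenter of the limit points.
Therefore $\Delta^*$ is a limit of these matrices, and we can write
\begin{equation}\label{eq:decomp}
\Delta^*=\Delta_1+\cdots+\Delta_q,\qquad\Delta_1,\ldots,\Delta_q\in\D .
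\end{equation}
The next lemma determines the possible summands.

\begin{lemma}\label{lem:summand}
Let $\Delta$ be one of the summands in~\eqref{eq:decomp}. There are $\alpha,\zeta\in\R$
such that all compatible $\mu,\nu\in T$ satisfy
\[
\Delta(\mu,\nu)=\sum_{W,U\in\Lat}(\mu-\nu)(W)\,(\mu-\nu)(U)
\big(\alpha\dim(W\cap U)+\zeta\dim W\cdot\dim U\big).
\]
\end{lemma}

\begin{proof}
For $W,U\in\Lat$ put
\[
\langle W,U\rangle\eqdef\frac{\Delta(0,W)+\Delta(0,U)-\Delta(W,U)}2,
\]
and extend this bilinearly to signed measures on $\Lat$. Note that $\langle0,U\rangle=0$.

Let $\mu,\nu\in T$ be compatible. By Lemma~\ref{lem:flat}, \eqref{eq:linear} is an equality
for $\Delta^*$. All the summands in~\eqref{eq:decomp} satisfy~\eqref{eq:linear}, so it is an
equality for $\Delta$ as well. Subtract from this equality one half of the equalities for
the pairs $(\mu,\mu)$ and $(\nu,\nu)$. The result is
\begin{equation}\label{eq:form}
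\Delta(\mu,\nu)=-\frac12\sum_{W,U}(\mu-\nu)(W)\,(\mu-\nu)(U)\,\Delta(W,U)
=\langle\mu-\nu,\mu-\nu\rangle .
\end{equation}
It remains to compute the form $\langle\cdot,\cdot\rangle$.

Suppose that $W,W',U$ have a common adapted basis and that $W\cap W'=0$. Let
$\mu=(\delta_W+\delta_{W'})/2$ and $\nu=(\delta_0+\delta_{W+W'})/2$. By~\eqref{eq:flat} we have
$\Delta^*(\mu,\nu)=0$, and therefore $\Delta(\mu,\nu)=0$. Since $\sqrt\Delta$ is a
pseudometric,
\[
\Delta(\mu,U)-\Delta(\mu,0)=\Delta(\nu,U)-\Delta(\nu,0).
\]
By~\eqref{eq:form} this says that $\langle\mu,U\rangle=\langle\nu,U\rangle$, that is,
\begin{equation}\label{eq:additive}
\langle W\oplus W',U\rangle=\langle W,U\rangle+\langle W',U\rangle .
\end{equation}

Now let $\ell,\ell'$ be distinct lines, and let $\ell''$ be a third line in the plane
$\Pi=\ell\oplus\ell'$. If $L$ is a line outside $\Pi$, then~\eqref{eq:additive} gives
\[
\langle\ell,L\rangle+\langle\ell'',L\rangle=\langle\Pi,L\rangle
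=\langle\ell',L\rangle+\langle\ell'',L\rangle,
\]
so $\langle\ell,L\rangle=\langle\ell',L\rangle$. The same conclusion holds if $L\subseteq\Pi$
and $L\ne\ell,\ell'$. Indeed, since $d\ge3$ there is a line $\ell_0$ outside $\Pi$. Then $L$
lies in neither $\ell\oplus\ell_0$ nor $\ell'\oplus\ell_0$, so both numbers equal
$\langle\ell_0,L\rangle$.

Thus for $\ell\ne L$ the number $\langle\ell,L\rangle$ depends only on $L$. By symmetry it is
a constant $\zeta$. Expanding $\langle\Pi,\Pi\rangle$ by~\eqref{eq:additive} in two ways gives
\[
\langle\ell,\ell\rangle+\langle\ell'',\ell''\rangle+2\zeta
=\langle\ell',\ell'\rangle+\langle\ell'',\ell''\rangle+2\zeta .
\]
So $\langle\ell,\ell\rangle$ is also a constant, which we write as $\alpha+\zeta$. Any two
subspaces $W,U$ have a common adapted basis. Expanding in it by~\eqref{eq:additive}, we get
$\langle W,U\rangle=\alpha\dim(W\cap U)+\zeta\dim W\cdot\dim U$.
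\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:equality}]
For distinct lines $\ell,\ell'$ we have $\Delta^*(\ell,\ell')=2$ by~\eqref{eq:flat}, while
each summand in~\eqref{eq:decomp} satisfies $\Delta(\ell,\ell')=2\alpha$ in the notation of
Lemma~\ref{lem:summand}. Hence some summand $\Delta$ has $\alpha>0$.

Let $\xi,\eta\in\Sigma$. By~\eqref{eq:mean}, the formula of Lemma~\ref{lem:summand} for
$\Delta(\mu_\xi,\mu_\eta)$ is unchanged if we replace $\zeta$ by $-\alpha/d$. After this
replacement, all terms in which $W$ or $U$ equals $0$ or $\F_p^d$ vanish. Comparison
with~\eqref{eq:building} gives
\[
\forall\,\xi,\eta\in\Sigma,\qquad\Delta(\mu_\xi,\mu_\eta)=\alpha\,d_\B(\xi,\eta)^2 .
\]
By the definition of $\D$, the matrix $\Delta$ is a limit of multiples of matrices of squared
distances between points of $X$. Therefore $\Sigma$ embeds into $X$ with distortion
arbitrarily close to $1$.
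\end{proof}

\section{Expanders inside buildings}\label{sec:inside}

Here we prove Proposition~\ref{prop:inside}, using the notation of Section~\ref{sec:Hm}. The
proof rests on the familiar fact that polynomial matrices of bounded degree almost preserve
the filtration by degree.

Regard $M=R_m^3$ as a vector space of dimension $3m$ over $\F_2$. For $0\le r\le m$, let
$M_r\subseteq M$ consist of the vectors whose entries are represented by polynomials of degree
less than $r$. Thus $\dim M_r=3r$. For $g\in\SL_3(R_m)$, let $\xi_g\in\B_{3m}(\F_2)$ be the
indicator function of the chain $\{gM_1,\ldots,gM_{m-1}\}$.

Given $g,g'\in\SL_3(R_m)$, choose a basis $e_1,\ldots,e_{3m}$ that is adapted to both chains,
and put
\[
a_i=\min\{r:\ e_i\in gM_r\},\qquad a_i'=\min\{r:\ e_i\in g'M_r\}.
\]
The $i$th coordinate of $\sum_W\xi_g(W)\1_W$ is $m-a_i$. Each of the values $1,\ldots,m$ occurs
exactly three times among the $a_i$, and likewise among the $a'_i$. So $\sum_i(a_i-a_i')=0$,
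and Section~\ref{sec:apartments} gives
\begin{equation}\label{eq:levels}
d_\B(\xi_g,\xi_{g'})^2=\sum_{i=1}^{3m}(a_i-a_i')^2 .
\end{equation}

\begin{lemma}\label{lem:near}
If $g$ and $g'$ are adjacent in $H_m$, then $d_\B(\xi_g,\xi_{g'})^2\le3m$.
\end{lemma}

\begin{proof}
We have $g'=gs$ and $g=g's$ for some $s\in S$, and $sM_r\subseteq M_{r+1}$ for $r<m$. Hence
$g'M_r\subseteq gM_{r+1}$ and $gM_r\subseteq g'M_{r+1}$. It follows that $|a_i-a_i'|\le1$ for
all $i$, and we conclude by~\eqref{eq:levels}.
\end{proof}

\begin{lemma}\label{lem:far}
If $g,g'\in\SL_3(R_m)$ are independent and uniformly distributed, then
\[
\E\,d_\B(\xi_g,\xi_{g'})^2\ge\frac{m^3}{12}.
\]
\end{lemma}

\begin{proof}
Put $r=\lfloor m/4\rfloor$. Take a nonzero $v\in M_r$, and let $k<r$ be the largest integer with
$v\in t^kM$. Since $R_m$ is a local ring, $\SL_3(R_m)$ acts transitively on the vectors that have
an invertible entry. So the orbit of $v$ is $t^kM\smallsetminus t^{k+1}M$. This orbit has
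$7\cdot8^{m-k-1}$ elements, of which $7\cdot8^{m-r-k-1}$ lie in $M_{m-r}$. Hence
$gv\in g'M_{m-r}$ with probability $8^{-r}$, and
\[
\E\,|gM_r\cap g'M_{m-r}|=1+(8^r-1)8^{-r}\le2 .
\]
By Jensen's inequality, $\E\dim(gM_r\cap g'M_{m-r})\le1$.

The number of indices $i$ with $a_i\le r$ and $a'_i>m-r$ equals $3r-\dim(gM_r\cap g'M_{m-r})$. Its
expectation is therefore at least $3r-1\ge(3m-13)/4\ge m/3$, where we used $m\ge8$. Each such
index satisfies $a'_i-a_i>m-2r\ge m/2$. The lemma now follows from~\eqref{eq:levels}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inside}]
Fix $\varepsilon>0$, and compose $g\mapsto\xi_g$ with an embedding of its image into $X$ of
distortion at most $1+\varepsilon$. Substituting this map into~\eqref{eq:gamma} and using
Lemma~\ref{lem:near} and Lemma~\ref{lem:far}, we get
\[
\gamma(H_m,d_X^2)\ge\frac1{(1+\varepsilon)^2}\cdot\frac{m^3/12}{3m}
=\frac{m^2}{36(1+\varepsilon)^2}.
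\]
Now let $\varepsilon\to0$.
\end{proof}

\end{document}
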